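\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=27mm]{geometry}

\title{The Maximal Lattice Width of Lattice-Free\\ Convex Sets in Dimension Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\TT}{\mathcal{T}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Flt}{Flt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
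\maketitle

\begin{abstract}
A full-dimensional closed convex set is lattice-free if no integer point lies in its interior. We prove that every lattice-free set in $\R^3$ has lattice width at most $2+\sqrt2$. Up to unimodular transformations, equality holds for exactly one set, a tetrahedron found by Codenotti and Santos. This confirms their conjecture and determines the flatness constant in dimension three. In terms of the covering minima of Kannan and Lov\'asz, the result is the sharp inequality $\mu_3\le(2+\sqrt2)\mu_1$. The proof combines a degree argument on the space of positive definite quadratic forms with elementary volume estimates, and it needs no machine computation.
\end{abstract}

\noindent\emph{Mathematics Subject Classification (AMS 2020):} Primary: 52C07; Secondary: 11H06, 11H55, 52A40, 52C17

\smallskip
\noindent\emph{Key words and phrases:} covering minimum; flatness constant; lattice-free body; lattice width; perfect form

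\section{Introduction}

Let $\KK^n$ be the family of $n$-dimensional closed convex subsets of $\R^n$. Its bounded members are the \emph{convex bodies}. A set $K\in\KK^n$ is \emph{lattice-free} (or \emph{hollow}) if it has no interior point in $\Z^n$. For $X\subseteq\R^n$ and $u\in\R^n$ put $w(X,u):=\sup\{u^\top(x-y):x,y\in X\}$. The \emph{lattice width} of $K$ is
\[
 w(K):=\min\{w(K,u):u\in\Z^n\setminus\{o\}\}.
\]
By Khinchin's flatness theorem \cite{Kh}, the supremum $\Flt(n)$ of $w(K)$ over all lattice-free $K\in\KK^n$ is finite. It is called the \emph{flatness constant}, and it is a basic quantity in the geometry of numbers and in integer programming.

The growth of $\Flt(n)$ has been studied intensively. For example, $(2-o(1))n\le\Flt(n)\le O(n\sqrt{\log n})$ by \cite{MSW} and \cite{LRR}. Exact values, however, have been known only for $n\le2$; see the account in \cite{ACFH}. Trivially $\Flt(1)=1$, and Hurkens \cite{Hu} showed in 1990 that $\Flt(2)=1+2/\sqrt3$. Averkov and Wagner \cite{AW} complemented his theorem by sharp inequalities between lattice width and area, with a view to lattice-free sets in three-space.

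The contribution of this paper is the next value:
\[
 \Flt(3)=2+\sqrt2 .
\]
It was conjectured by Codenotti and Santos \cite{CS}. We also show that the extremal set is unique.

The planar proofs in \cite{Hu,AW} run through the types of maximal lattice-free polygons. We use no classification of this kind. Planes separating $K$ from integer points yield affine maps which send $K$ into a small lattice polytope and whose linear part $-M$ satisfies $\tr M\ge1$. A degree argument selects such a map, together with at most six integer vectors $u$, chords $d_u$ of $K$ and weights $c_u$. The selection is made so that $w(K)$ is bounded by a function of the eigenvalues of the matrix $\sum_u c_uMd_uu^\top$. The coefficients of its characteristic polynomial are then estimated through the widths and the volume of the image of $K$.

Section~\ref{results} states the results and compares them with earlier work. Section~\ref{prelims} collects standard tools. Section~\ref{aux} contains the volume and eigenvalue estimates. The degree argument is given in Section~\ref{degree}, and the proofs are completed in Section~\ref{proofs}.

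\section{Results}\label{results}

An affine bijection of $\R^3$ that maps $\Z^3$ onto itself is called \emph{unimodular}. Throughout the paper,
\[
 \omega:=2+\sqrt2 .
\]
Consider the tetrahedron with vertices
\[
 (\omega,\sqrt2,\omega),\qquad(-\sqrt2,\omega,-\omega),\qquad(-\omega,-\sqrt2,\omega),\qquad(\sqrt2,-\omega,-\omega),
\]
and the affine lattice of all triples of odd integers whose sum is $1$ modulo $4$. Let $\Delta$ be the image of this tetrahedron under a fixed affine map that takes this lattice onto $\Z^3$.

\begin{theorem}[Codenotti and Santos \cite{CS}]\label{cs}
The tetrahedron $\Delta$ is lattice-free, and $w(\Delta)=2+\sqrt2$.
\end{theorem}

Conjecture~1.2 of \cite{CS} states that no lattice-free convex body in $\R^3$ is wider than $\Delta$. Averkov, Codenotti, Macchia and Santos \cite{ACMS} proved that $\Delta$ is a strict local maximizer. They also showed $\Flt(3)<3.972$, improving a bound of Dash et al.~\cite{DDGNS}. For lattice-free polytopes with integer vertices the largest lattice width is $3$, see \cite{AKW}. Our main result is the following.

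\begin{theorem}\label{main}
Every lattice-free $K\in\KK^3$ satisfies
\begin{equation}\label{mainineq}
 w(K)\le 2+\sqrt2 .
\end{equation}
Equality holds if and only if $K$ is a unimodular image of $\Delta$.
\end{theorem}

For a convex body $K\subseteq\R^3$, the \emph{covering minimum} $\mu_j(K)$ of Kannan and Lov\'asz \cite{KL} is the infimum of all $t>0$ for which $tK+\Z^3$ meets every affine subspace of dimension $3-j$. In particular, $\mu_3(K)$ is the covering radius.

\begin{corollary}\label{cor}
Every convex body $K\subseteq\R^3$ satisfies
\[
 \mu_3(K)\le(2+\sqrt2)\,\mu_1(K).
\]
Equality holds if and only if $K$ is homothetic to a unimodular image of $\Delta$.
\end{corollary}

Thus, if a lattice arrangement of translates of a convex body in $\R^3$ meets every plane, then enlarging the bodies by the factor $2+\sqrt2$ produces a covering, and no smaller factor has this property.

\section{Preliminaries}\label{prelims}

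We write $o$ for the origin, $e_1,e_2,e_3$ for the standard basis, $|\cdot|$ for the Euclidean norm, and $t_+:=\max\{t,0\}$. The \emph{difference body} of a compact convex set $L$ is $DL:=L-L$.

\subsection*{Convex geometry}

For a compact convex set $L\subseteq\R^3$ one has
\begin{equation}\label{chords}
 |\det(\xi_1,\xi_2,\xi_3)|\le 6\vol L\qquad\text{for all }\xi_1,\xi_2,\xi_3\in DL .
\end{equation}
This follows by induction from the standard fact that the volume of a convex body in $\R^n$ is at least $1/n$ times the length of a chord times the volume of the projection along that chord.

\begin{lemma}\label{octagon}
Suppose that $w(L,u)\le1$ and $w(L,v)\le1$, and put $\alpha^\pm:=w(L,u\pm v)-1$. Then for all $\xi,\xi'\in DL$,
\[
 |(u^\top\xi)(v^\top\xi')-(v^\top\xi)(u^\top\xi')|\le1+(\alpha^+)_+(\alpha^-)_+\le 2 .
\]
\end{lemma}

\begin{proof}
Let $a:=(\alpha^+)_+$ and $b:=(\alpha^-)_+$, so that $a,b\in[0,1]$. The point $(u^\top\xi,v^\top\xi)$ lies in the convex hull of $\pm(1,a)$, $\pm(a,1)$, $\pm(1,-b)$, $\pm(b,-1)$, and likewise for $\xi'$. Any two of these eight points have determinant at most $1+ab$ in absolute value.
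\end{proof}

For affine functions $\varphi,\psi$ on $\R^2$, let $\varphi\wedge\psi$ be the determinant of their gradients.

\begin{lemma}\label{minkowski}
Let $\varphi_1,\dots,\varphi_m$ be affine functions on $\R^2$ with constant sum $s$, all non-negative on a non-empty compact convex set $C$. Then
\[
 2\area(C)\sum_{i<j}\varphi_i\wedge\varphi_j\le s^2 .
\]
\end{lemma}

\begin{proof}
The gradients are the edges of a closed polygon, and the sum is twice its signed area. We may reorder the functions so that this area is maximal, and we may assume that it is positive. Exchanging two consecutive strings of edges does not increase the area. Hence any three vertices, in cyclic order, are non-negatively oriented, and the polygon is convex. After a rotation of the polygon by a right angle, its mixed area with $C$ equals $\frac12\sum_i\max_{x\in C}(-\nabla\varphi_i^\top x)\le s/2$. Now apply Minkowski's inequality for mixed areas \cite[Section~7.2]{Schn}.
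\end{proof}

\subsection*{Matrices}

Let $Y$ be a real $3\times3$ matrix with eigenvalues $\zeta_1,\zeta_2,\zeta_3$. We denote their elementary symmetric functions by $\sigma_1(Y),\sigma_2(Y),\sigma_3(Y)$, and the sum of the singular values of $Y$ by $\|Y\|_*$. We put $\sym Y:=\frac12(Y+Y^\top)$. By Schur's inequality, $\tr(Y^\top Y)\ge\sum|\zeta_j|^2$, with equality only for normal $Y$. The real Jordan form shows that
\begin{equation}\label{schur}
 \inf_{G\succ0}\tr(G^{-1}Y^\top GY)=\sum|\zeta_j|^2 ,
\end{equation}
where $G\succ0$ means that $G$ is symmetric and positive definite.

\begin{lemma}\label{cayley}
Let $S\succ0$, let $W$ be skew-symmetric, and put $Y':=S^{-1/2}YS^{-1/2}$. Then $\det(S+W)\ge\det S$ and
\[
 \tr\bigl(Y(S+W)^{-1}\bigr)\le\tfrac12\bigl(\tr Y'+\|Y'\|_*\bigr).
\]
For given $S$ and invertible $Y$, equality holds for at most one $W$.
\end{lemma}

\begin{proof}
The matrix $W':=S^{-1/2}WS^{-1/2}$ is skew-symmetric. Hence $\det(I+W')\ge1$, and $O:=2(I+W')^{-1}-I$ is orthogonal. The trace in question equals $\frac12(\tr Y'+\tr(Y'O))$. By the singular value decomposition, $\tr(Y'O)\le\|Y'\|_*$, and for invertible $Y'$ only one orthogonal matrix gives equality.
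\end{proof}

\subsection*{Ternary quadratic forms}

The \emph{Ryshkov polyhedron} $\RR$ consists of all symmetric $3\times3$ matrices $H$ with $u^\top Hu\ge1$ for every $u\in\Z^3\setminus\{o\}$. For $H\in\RR$ let $U(H)$ be the set of all $u\in\Z^3$ with $u^\top Hu=1$. In such sets we always identify $u$ with $-u$. The following is classical and goes back to Gauss, Korkine and Zolotarev, and Voronoi; see \cite[Section~3.1]{Schu}.

\begin{proposition}\label{ryshkov}
The set $\RR$ is a locally finite polyhedron contained in the cone of positive definite matrices. For every vertex $V$ of $\RR$ there is a basis $b_1,b_2,b_3$ of $\Z^3$ such that, with $b_0:=o$,
\[
 U(V)=\{b_i-b_j:0\le i<j\le3\}.
\]
\end{proposition}

Every face of $\RR$ contains a vertex. Thus each $U(H)$ can be viewed as a set of edges of the complete graph on four nodes, and the matrices $uu^\top$ with $u\in U(H)$ are linearly independent. Three of the vectors are linearly independent exactly when they form a spanning tree, and then they are a basis of $\Z^3$.

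If $U(H)$ spans $\R^3$, we call it a \emph{frame}. A frame is the complete graph, a four-cycle with a chord, a four-cycle, a triangle with a pendant edge, or a tree. Let $\BB$ be the set of all $H\in\RR$ for which $U(H)$ is a frame. It is a union of bounded faces of $\RR$, and is the complex studied by Soul\'e \cite{So}. The points at which $U(H)$ equals a given tree form the relative interior of a three-dimensional face.

Let $U$ be a frame. A \emph{$U$-cell} is a set of the form
\[
 \{p\in\Z^3: u^\top p\in\{k_u,k_u+1\}\text{ for all }u\in U\},\qquad k_u\in\Z .
\]
If $|U|=6$, the planes $u^\top x=k$ with $u\in U$ and $k\in\Z$ cut out a triangulation $\TT_U$ of $\R^3$ with vertex set $\Z^3$. In the coordinates $y_i=b_i^\top x$, its tetrahedra arise from
\begin{equation}\label{alcove}
 0\le y_1\le y_2\le y_3\le1
\end{equation}
by permutations of the coordinates and integer translations.

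We use three types of subsets of the cube $\{0,1\}^3$. A \emph{prism} is a unimodular image of the set obtained by deleting both ends of an edge. An \emph{octahedron} is a unimodular image of the set obtained by deleting two opposite vertices. A \emph{Kuhn simplex} is the vertex set of a path of three edges which joins two opposite vertices; these two vertices form its \emph{diagonal}. If a frame $U$ contains a triangle, then every $U$-cell is contained in a prism.

\section{Auxiliary results on volumes and eigenvalues}\label{aux}

Let $K\subseteq\R^3$ be a convex body and $E\subseteq\R^3$ a finite set. We call an affine map $f$ \emph{barycentric over $E$} if
\[
 f=\sum_{p\in E}\beta_p\,p,
\]
where the \emph{weights} $\beta_p$ are affine functions, non-negative on $K$, with sum $1$. Then $f(K)\subseteq\conv E$, but the volume of $f(K)$ is usually much smaller than that of $\conv E$. If a point of $E$ is moved and keeps its weight, we obtain another barycentric map.

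In the next two proofs we may assume that $f$ is invertible. We then regard the weights as affine functions of $x=f(v)\in\R^3$, and we write $\partial$ for $\partial/\partial x_3$.

\begin{lemma}\label{prism}
Let $f$ be barycentric over a prism. Then $6\vol f(K)\le1$. Suppose moreover that the weights of the two ends of one of the three parallel edges have sum at most $\theta\le1$ on $K$. Then $6\vol f(K)\le1-(1-\theta)^3$.
\end{lemma}

\begin{proof}
Take the prism to be $\{q_1,q_2,q_3\}\times\{0,1\}$, where the $q_k$ span a triangle of area $\frac12$. Then $\lambda_k:=\beta_{(q_k,0)}+\beta_{(q_k,1)}$ is the $k$-th barycentric coordinate of $(x_1,x_2)$ in this triangle. The numbers $s_k:=\partial\beta_{(q_k,1)}$ have sum $1$. Since $0\le\beta_{(q_k,1)}\le\lambda_k$ on $f(K)$, a vertical chord of $f(K)$ of length $h$ satisfies $|s_k|h\le\lambda_k$ for all $k$. These inequalities and $h\ge0$ define a pyramid over the triangle of height $1/\sum|s_k|\le1$. This proves the first bound.

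The part $\lambda_k\ge\theta$ of the pyramid contains the homothetic copy of the pyramid with center $(q_k,0)$ and ratio $1-\theta$. This proves the second bound.
\end{proof}

\begin{lemma}\label{octahedron}
Let $f$ be barycentric over an octahedron. Then $6\vol f(K)\le1.031$.
\end{lemma}

\begin{proof}
Take the octahedron to be the cube without $(0,0,0)$ and $(1,1,1)$. Then
\[
 x_1=\beta_{100}+\beta_{101}+\beta_{110},\qquad
 x_2=\beta_{010}+\beta_{011}+\beta_{110},\qquad
 x_3=\beta_{101}+\beta_{011}+\beta_{001},
\]
and $\beta_{110}-\beta_{001}=x_1+x_2-1$. Hence there are numbers $n_1,n_2,\rho$ with sum $1$ such that
\begin{gather*}
 \partial\beta_{110}=\partial\beta_{001}=-\rho,\qquad
 \partial\beta_{100}=-n_1,\qquad \partial\beta_{010}=-n_2,\\
 \partial\beta_{101}=n_1+\rho,\qquad \partial\beta_{011}=n_2+\rho .
\end{gather*}
Reflection in the center of the cube changes the sign of $\rho$, so we assume $\rho\ge0$.

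If $n_2\le0$, we move $(0,1,0)$ to $(0,1,1)$. This multiplies the volume of the image by $1-n_2\ge1$ and yields a barycentric map over a prism, so Lemma~\ref{prism} applies. The case $n_1\le0$ is symmetric.

Now let $n_1,n_2>0$. Put $N:=1+\rho$, and define $\tau\in(-1,1)$, $\lambda\in[0,\frac12)$ and $t_1,t_2$ by
\[
 \frac{2\tau}{1+\tau^2}=\frac{n_1-n_2}{N},\qquad
 \lambda:=\frac{\rho(1+\tau^2)}{2N},\qquad
 t_1:=\frac{1+\tau}2,\qquad t_2:=\frac{1-\tau}2 .
\]
Note that $\lambda(n_1-n_2)=\rho\tau$. The functions
\[
 A_1:=\frac{\beta_{101}}{n_1+\rho},\qquad A_2:=\frac{\beta_{011}}{n_2+\rho},\qquad
 B_1:=\frac{\beta_{100}}{n_1},\qquad B_2:=\frac{\beta_{010}}{n_2}
\]
satisfy $\partial A_i=1$ and $\partial B_i=-1$. Therefore the six functions
\begin{align*}
 \varphi_1&:=(1-\lambda)n_1(A_1+B_1)+\lambda n_2(A_1+B_2),\\
 \varphi_2&:=t_1(\rho A_1+\beta_{110}),\qquad
 \varphi_3:=t_2(\rho A_2+\beta_{110}),\\
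 \varphi_4&:=(1-\lambda)n_2(A_2+B_2)+\lambda n_1(A_2+B_1),\\
 \varphi_5&:=t_2(\rho A_2+\beta_{001}),\qquad
 \varphi_6:=t_1(\rho A_1+\beta_{001})
\end{align*}
depend only on $(x_1,x_2)$. Their sum is $\sum_p\beta_p=1$. Direct computation gives
\begin{align*}
 \varphi_1-\varphi_4&=(1-2\lambda)(x_1-x_2)-2\rho t_1t_2(A_1-A_2),\\
 \varphi_2+\varphi_3-\varphi_5-\varphi_6&=x_1+x_2-1,\\
 \varphi_2\wedge\varphi_3+\varphi_5\wedge\varphi_6&=\rho t_1t_2\,(A_1-A_2)\wedge(x_1+x_2).
\end{align*}
Since the gradients sum to zero, we obtain
\[
 \sum_{i<j}\varphi_i\wedge\varphi_j
 =\tfrac12(\varphi_1-\varphi_4)\wedge(\varphi_2+\varphi_3-\varphi_5-\varphi_6)
 +\varphi_2\wedge\varphi_3+\varphi_5\wedge\varphi_6=1-2\lambda .
\]

Let $C_h$ be the convex set of all $(x_1,x_2)$ over which $f(K)$ has a vertical chord of length at least $h$. At the upper end of such a chord we have $A_1,A_2\ge h$. Hence $\varphi_i\ge\nu_ih$ on $C_h$, where $\nu_i$ is the coefficient of $A_1$ or $A_2$ in $\varphi_i$. These coefficients have sum $N$. Thus $C_h$ is empty for $h>1/N$. For $h\le1/N$, Lemma~\ref{minkowski} applied to the functions $\varphi_i-\nu_ih$ gives $\area(C_h)\le(1-Nh)^2/(2-4\lambda)$. Integration over $h$ yields
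\[
 6\vol f(K)\le\frac1{N(1-2\lambda)}=\frac1{1-\rho\tau^2}.
\]
Finally, $|n_1-n_2|\le1-\rho$ implies $|\tau|\le(1-\sqrt\rho)/(1+\sqrt\rho)$. Since $r(1-r)/(1+r)\le3-2\sqrt2$ on $[0,1]$, we get $\rho\tau^2<0.03$, and the assertion follows.
\end{proof}

\begin{lemma}\label{cube}
Let $f$ be barycentric over $\{0,1\}^3$, and let $0\le\theta\le1$.
\begin{enumerate}[I.]
\item If the weights of the two ends of some edge have sum at most $\theta$ on $K$, then $6\vol f(K)\le2-(1-\theta)^3$. In particular, $6\vol f(K)\le2$ always holds.
\item If some vertex has weight zero and the opposite vertex has weight at most $\theta$ on $K$, then $6\vol f(K)\le2.031-(1-\theta)^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Jacobian of $f=(f_1,f_2,f_3)$ is linear in each component.

For Part~I put $\lambda_{ij}:=\beta_{ij0}+\beta_{ij1}$ and assume $\lambda_{11}\le\theta$. We have $f_2=\lambda_{01}+\lambda_{11}$. Both maps $(f_1,\lambda_{01},f_3)$ and $(f_1,\lambda_{11},f_3)$ are barycentric over prisms. Apply the first bound of Lemma~\ref{prism} to the former and the second bound to the latter.

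For Part~II assume $\beta_{000}=0$ and $\beta_{111}\le\theta$. The map $(f_1,f_2,f_3-\beta_{111})$ is barycentric over an octahedron. The map $(f_1,f_2,\beta_{111})$ is barycentric over the prism $\{p\in\{0,1\}^3:p_3\le p_1\}$, in which the edge $p_3=1$ has weight $\beta_{111}$. Apply Lemmas~\ref{octahedron} and~\ref{prism}.
\end{proof}

We turn to eigenvalues. Put
\[
 \delta:=\frac1{25},\qquad \gamma:=\frac{(\omega-1)^2}{4}=\frac{3+2\sqrt2}{4}.
\]
For a real $3\times3$ matrix $Y$ with eigenvalues $\zeta_j$, we define
\[
 r_j:=\operatorname{Re}\sqrt{\zeta_j}=\sqrt{\tfrac12(|\zeta_j|+\operatorname{Re}\zeta_j)},\qquad
 \Phi(Y):=\Bigl(\sum_{j=1}^3\max\{r_j,\delta\}\Bigr)^2 .
\]

\begin{lemma}\label{spectral}
Let $Y$ have spectral radius at most $1$, and write $\sigma_k=\sigma_k(Y)$. Suppose that $\sigma_1\le1$ and
\begin{equation}\label{goal}
 (\sigma_2)_++2\sqrt{\omega|\sigma_3|}\le\gamma .
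\end{equation}
Then $\Phi(Y)\le\omega$. If $\Phi(Y)=\omega$, then $\sigma_1=1$, $\sigma_3>0$, and equality holds in \eqref{goal}.
\end{lemma}

\begin{proof}
By \eqref{goal} we have $|\sigma_3|<0.16$. Assume $\sqrt{\Phi(Y)}\ge\sqrt\omega>1.847$. Since $r_j\le1$ for all $j$, at most one $r_j$ is smaller than $\delta$.

Suppose that $r_3<\delta$. Then $\zeta_3$ is real, and $\zeta_1,\zeta_2$ are positive or complex conjugate. With $g:=\sqrt{\zeta_1\zeta_2}\le1$ we have
\[
 \zeta_1+\zeta_2+2g=(r_1+r_2)^2>3.26 .
\]
Hence $\zeta_1+\zeta_2>1.26$, and so $\zeta_3<-0.26$. Moreover, $(1-\zeta_1)(1-\zeta_2)\ge0$ gives $(1+g)^2>3.26$, so $g>0.8$. Then $|\sigma_3|>0.16$, a contradiction.

Thus all $r_j\ge\delta$. It follows that $\sigma_3>0$, and that $t:=\sqrt{\Phi(Y)}$ is the sum of the principal square roots of the $\zeta_j$. Squaring twice gives $\sigma_2=h(t)$, where
\[
 h(s):=\tfrac14(s^2-\sigma_1)^2-2s\sqrt{\sigma_3}.
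\]
The function $h$ is strictly increasing for $s\ge\sqrt\omega$. Therefore
\[
 \sigma_2=h(t)\ge h(\sqrt\omega)\ge\gamma-2\sqrt{\omega\sigma_3}\ge(\sigma_2)_+ ,
\]
and equality must hold throughout.
\end{proof}

We shall verify \eqref{goal} in two ways. First, for $0\le z\le1$, the inequality $\sqrt{2\omega z}\le(1+\omega z)/\sqrt2$ gives
\begin{equation}\label{sharp}
 \frac{1-z^2}{2}+2\sqrt{\omega\,\frac{z(1-z)^2}{2}}\le2\gamma(1-z)(\sqrt2-1+z)\le\gamma ,
\end{equation}
and the left side equals $\gamma$ only for $z=1/\omega$. Second, we have $2\sqrt{\omega|\sigma_3|}\le7.2|\sigma_3|+\omega/7.2$ and $\gamma-\omega/7.2=0.98291\ldots$. Hence \eqref{goal} holds strictly whenever
\begin{equation}\label{linear}
 (\sigma_2)_++7.2\,|\sigma_3|\le0.9829 .
\end{equation}

Our matrices have the form $\Xi=\sum_ic_i\xi_iu_i^\top$. By the Cauchy--Binet formula,
\begin{equation}\label{binet}
\begin{gathered}
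 \sigma_1(\Xi)=\sum_ic_i\,u_i^\top\xi_i,\qquad
 \sigma_2(\Xi)=\sum_{i<j}c_ic_jm_{ij},\\
 \sigma_3(\Xi)=\sum_{i<j<k}c_ic_jc_k\det(u_i,u_j,u_k)\det(\xi_i,\xi_j,\xi_k),
\end{gathered}
\end{equation}
where $m_{ij}:=(u_i^\top\xi_i)(u_j^\top\xi_j)-(u_j^\top\xi_i)(u_i^\top\xi_j)$.

\begin{lemma}\label{fourcycle}
Let $u_1,\dots,u_4$ span $\R^3$ and have sum $o$. Let $\xi_1,\dots,\xi_4$ satisfy $|u_j^\top\xi_i|\le1$ and $|(u_1+u_2)^\top\xi_i|\le1$ for all $i,j$. Let $c_1,\dots,c_4\ge0$ have sum $1$, and put $\Xi:=\sum c_i\xi_iu_i^\top$ and $T:=\sum_{i<j<k}c_ic_jc_k$. Then $T\le\frac1{16}$ and
\[
 \sigma_2(\Xi)_++6T\le0.8908 .
\]
\end{lemma}

\begin{proof}
Put $a:=c_1+c_2$ and $b:=c_3+c_4$. Then $T=c_1c_2b+c_3c_4a\le ab/4\le1/16$. In particular, the assertion holds whenever $\sigma_2\le\frac12$.

Since $\sigma_2$ is affine in each $\xi_i$, we may assume that every $\xi_i$ is a vertex of the polytope defined by the constraints. In the coordinates $y_j=u_j^\top\xi$, the vertices are the four \emph{long} vectors $\pm(1,-1,1,-1)$, $\pm(1,-1,-1,1)$ and eight vectors with one entry $1$, one entry $-1$ and two zeros. So the $m_{ij}$ are integers not exceeding $2$.

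Call $\{i,j\}$ \emph{double} if $m_{ij}=2$. In that case $y_iy_j=1$ holds for one of $\xi_i,\xi_j$. That vector is long, and the pair joins $\{1,2\}$ to $\{3,4\}$. A long $\xi_i$ has $y_iy_j=1$ for only one $j\ne i$. Hence there are at least as many long $\xi_i$ as double pairs. Furthermore, $m_{12}=0$ if $\xi_1,\xi_2$ are both long, and likewise for $m_{34}$.

If the double pairs are pairwise disjoint, then $\sigma_2\le\sum_{i<j}c_ic_j+\frac12\sum c_i^2=\frac12$. If there are four double pairs, then $\sigma_2=2ab\le\frac12$. Two cases remain.

\emph{Case 1:} there are exactly two double pairs and they meet, say in the index $1$. Write $c_1=a/2+d$. Then
\begin{align*}
 \sigma_2+6T&\le c_1c_2(1+6b)+c_3c_4(1+6a)+ab+c_1b\\
 &\le\frac14+\frac52ab+bd-(1+6b)d^2\le\frac14+\frac52ab+\frac{b^2}{4+24b}.
\end{align*}
The last term is at most $b(3+2b)/128$, because $(3+2b)(4+24b)-128b=12(1-2b)^2$. Hence
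\[
 \sigma_2+6T\le\frac14+\frac{323b-318b^2}{128}\le\frac14+\frac{323^2}{512\cdot318}<0.8908 .
\]

\emph{Case 2:} there are exactly three double pairs. Then three of the $\xi_i$ are long, and by symmetry we may assume $m_{12}=0$, $c_2=a/2-d$ and $c_4=b/2-d'$ with $d,d'\ge0$. We obtain $\sigma_2\le c_3c_4+2ab-c_2c_4$, and therefore
\begin{align*}
 \sigma_2+6T&\le\frac{b^2}4+\frac{13}4ab+b\Bigl(\frac d2-6d^2\Bigr)+a\Bigl(\frac{d'}2-6d'^2\Bigr)\\
 &\le\frac{13}4b-3b^2+\frac1{96}\le\frac{171}{192}<0.8908 .\qedhere
\end{align*}
\end{proof}

\section{The choice of a frame}\label{degree}

In this section $K\subseteq\R^3$ is a lattice-free convex body, $w:=w(K)$, and $v_0$ is an interior point of $K$.

For every $u\in\Z^3\setminus\{o\}$ take a maximizer of $u^\top d$ over $d\in DK$ and multiply it by $w/w(K,u)\le1$. This gives vectors $d_u$ with
\begin{equation}\label{du}
 d_u\in DK,\qquad u^\top d_u=w,\qquad |d_u|\le C/|u| ,
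\end{equation}
where $C$ depends only on $K$. We choose them so that $d_{-u}=-d_u$.

For every $p\in\Z^3$ let $a_p$ maximize $a^\top(p-v_0)$ over the polar body of $K-v_0$. The maximum is the Minkowski functional of $K-v_0$ at $p-v_0$. Since $K$ is lattice-free,
\[
 a_p^\top(v-v_0)\le1\le a_p^\top(p-v_0)\qquad\text{for all }v\in K .
\]
The vectors $a_p$ are bounded, and $a_p^\top(p-v_0)\to\infty$ as $|p|\to\infty$. Hence, for every fixed $R$,
\begin{equation}\label{outward}
 a_p^\top(x-v_0)>0\qquad\text{if }|p-x|\le R\text{ and }|x|\text{ is sufficiently large}.
\end{equation}

For a finitely supported probability measure $\pi$ on $\Z^3$ put
\[
 a(\pi):=\sum_p\pi_pa_p,\qquad M_\pi:=\sum_p\pi_p\,p\,a_p^\top,\qquad
 f_\pi(v):=\sum_p\pi_p\bigl(1-a_p^\top(v-v_0)\bigr)\,p .
\]
The linear part of $f_\pi$ is $-M_\pi$. We call $\pi$ \emph{balanced} if $a(\pi)=o$. In this case $f_\pi$ is barycentric over $\supp\pi$, and
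\begin{equation}\label{trace}
 \tr M_\pi=\sum_p\pi_p\,a_p^\top(p-v_0)\ge1 .
\end{equation}
The balanced measures on a given finite set form a polytope, whose vertices are supported on at most four points. So for every balanced $\pi$ there are numbers $\lambda_E\ge0$ with sum $1$, indexed by the sets $E\subseteq\supp\pi$ with $1\le|E|\le4$, such that
\begin{equation}\label{carath}
 w(f_\pi(K),u)\le\sum_E\lambda_E\,w(E,u)\qquad\text{for all }u\in\R^3 .
\end{equation}

Let $\TT$ be a unimodular image of a triangulation $\TT_U$. The barycentric coordinates of a point $x$ in $\TT$ form a measure $\pi_\TT(x)$, which depends continuously on $x$. By \eqref{outward} and Brouwer's theorem, the map $x\mapsto a(\pi_\TT(x))$ has a zero. Thus \emph{some tetrahedron of $\TT$ carries a balanced measure}. This observation is a dual form of a covering criterion of Balitskiy \cite[Lemma~5.3]{Ba}; related criteria appear in \cite{LX,Xu}. The next proposition chooses the measure and the triangulation simultaneously.

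\begin{proposition}\label{frame}
There exist a frame $U$, numbers $c_u\ge0$ $(u\in U)$ with sum $1$, a balanced measure $\pi$, and a barycentric map $f$ over a $U$-cell, with the following properties. Here $-M$ denotes the linear part of $f$, and
\[
 \xi_u:=Md_u,\qquad \Xi:=\sum_{u\in U}c_u\,\xi_uu^\top .
\]
\begin{enumerate}[I.]
\item The vectors $u$ with $c_u>0$ span $\R^3$, the spectral radius of $\Xi$ is at most $1$, and $w\le\Phi(\Xi)$.
\item If $|U|\ge4$, then $f=f_\pi$ and $\supp\pi$ lies in the cell. If $|U|=6$, then $\supp\pi$ lies in a tetrahedron of $\TT_U$.
\item If $|U|=3$, then after a unimodular transformation $U=\{e_1,e_2,e_3\}$, the cell is $\{0,1\}^3$ and contains $\supp\pi$, and
\[
 f=(1-\theta)f_\pi+\theta f^0,\qquad 0\le\theta\le1,
\]
where $f^0$ is a convex combination of barycentric maps over Kuhn simplices. Moreover, one of the following holds:
\begin{enumerate}[(a)]
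\item $\theta=1$, or $\supp\pi$ misses both ends of some edge of the cube;
\item $\supp\pi$ misses $(0,0,0)$ and $(1,1,1)$, and $f^0$ is barycentric over a single Kuhn simplex whose diagonal is not this pair.
\end{enumerate}
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a continuous family of matrices.}
For a vertex $V$ of $\RR$, the set $\{H\in\BB:U(H)\subseteq U(V)\}$ is open in $\BB$, and these sets cover $\BB$. Let $(\lambda_V)$ be a locally finite partition of unity subordinate to this cover, and put
\[
 \pi'(H,x):=\sum_V\lambda_V(H)\,\pi_{\TT_{U(V)}}(x)\qquad(H\in\BB,\ x\in\R^3).
\]
Every $p\in\supp\pi'(H,x)$ satisfies
\begin{equation}\label{support}
 \lfloor u^\top x\rfloor\le u^\top p\le\lceil u^\top x\rceil\qquad\text{for all }u\in U(H).
\end{equation}
So the support lies in a $U(H)$-cell.

We modify this family inside each three-dimensional face $F$ of $\BB$. Let $\{u_1,u_2,u_3\}$ be the tree belonging to $F$, and use the coordinates $u_i^\top x$. At a point $H$ of the relative boundary of $F$, the frame $U(H)$ contains a further vector, which has the form $u_i\pm u_j$ or $\sum\varepsilon_iu_i$ with $\varepsilon\in\{\pm1\}^3$. For each of the four sign vectors $\varepsilon$, taken up to a common sign, let $F_\varepsilon$ be the closed set of all $H\in F$ with $\sum\varepsilon_iu_i\in U(H)$. These sets are pairwise disjoint, because at most one edge closes a four-cycle with a given tree on four nodes.

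Fix two different sign vectors $\varepsilon',\varepsilon''$. The integer translates of the Kuhn simplices with diagonal direction $\varepsilon'$ triangulate $\R^3$. Hence one of them carries a balanced measure $\kappa'$. Choose $\kappa''$ in the same way for $\varepsilon''$. Take a continuous $\chi:F\to[0,1]$ which equals $1$ on $F_{\varepsilon'}$ and $0$ on the other three sets $F_\varepsilon$, and put
\[
 M^0(H):=(1-\chi(H))M_{\kappa'}+\chi(H)M_{\kappa''}.
\]
Since $F$ is a ball, there are continuous maps $r:F\to F$ and $\theta:F\to[0,1]$ with two properties: on the boundary $r(H)=H$ and $\theta(H)=0$; and $r(H)$ lies on the boundary whenever $\theta(H)<1$. Indeed, let $r$ collapse a collar radially onto the boundary, and let $\theta$ grow from $0$ to $1$ across this collar.

On the rest of $\BB$ put $r(H):=H$ and $\theta(H):=0$. We obtain continuous maps
\[
 \pi(H,x):=\pi'(r(H),x),\qquad M(H,x):=(1-\theta(H))M_{\pi(H,x)}+\theta(H)M^0(H)
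\]
on $\BB\times\R^3$. As $U(r(H))\supseteq U(H)$, property \eqref{support} also holds for $\pi(H,x)$.

Suppose that $\pi=\pi(H,x)$ is balanced. Then $\tr M(H,x)\ge1$ by \eqref{trace}. We claim that $-M(H,x)$ is the linear part of a map $f$ as in Parts~II and~III, with $U=U(H)$. For $|U|\ge4$ this is clear. For $|U|=3$, translate $f_{\kappa'}$ and $f_{\kappa''}$ by integer vectors into a cube containing $\supp\pi$, and combine them with the coefficients $1-\chi(H)$ and $\chi(H)$ to get $f^0$. To obtain the alternative in Part~III, we replace $\chi$ by $\chi\circ r$ in the definitions of $M^0$ and $f^0$, and we keep this choice from now on. If $\theta(H)<1$, then $r(H)$ lies on the boundary of $F$. If $U(r(H))$ contains some $u_i\pm u_j$, then (a) holds by \eqref{support}. Otherwise $r(H)\in F_\varepsilon$ for some $\varepsilon$. Then $\supp\pi$ either consists of neighbors of one vertex of the cube and possibly that vertex, which gives (a), or it misses both ends of the diagonal with direction $\varepsilon$. In the latter case (b) holds after reflecting coordinates, by the choice of $\chi$.

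It remains to find $H$, $x$ and $c$ for which $\pi(H,x)$ is balanced and Part~I holds.

\smallskip
\emph{Step 2: the equations.}
For a symmetric matrix $X$ let $H(X)$ be the nearest point of $\RR$ with respect to the trace inner product, and let $Q(X):=H(X)-X$. By the description of the normal cones of a polyhedron,
\[
 Q(X)=\sum_{u\in U(H(X))}c_u(X)\,\frac{uu^\top}{|u|^2},\qquad c_u(X)\ge0 .
\]
Put $c_u(X):=0$ for all other $u$. By linear independence and local finiteness, the coefficients are unique and continuous in $X$. We work on the open set $\Omega:=\{X:Q(X)\succ0\}\times\R^3$ of a nine-dimensional space. On $\Omega$ we have $H(X)\in\BB$, and we define
\[
 Z:=\frac1w\sum_uc_u(X)\,d_uu^\top,\qquad \Xi:=w\,M(H(X),x)\,Z .
\]

Fix $\epsilon>0$. For a matrix $Y$ consider the function
\[
 G\mapsto\tr(G^{-1}Y^\top GY)+\epsilon(\tr G+\tr G^{-1})
\]
on the positive definite matrices. Its sublevel sets are compact. Any two positive definite matrices lie on a curve $t\mapsto A^\top e^{t\Lambda}A$ with diagonal $\Lambda\neq0$. Along such a curve the function is a non-negative combination of exponentials, and it is strictly convex. Hence it has a unique minimizer $G_\epsilon(Y)$, which depends continuously on $Y$. We put $g:=G_\epsilon(\Xi)^{1/2}$.

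Next let $\psi(t):=\sqrt{\min\{1,\max\{t,\delta^2\}\}}$. Applying $\psi$ to the eigenvalues of a symmetric matrix, we define
\[
 S'(Y):=\psi\Bigl(\tfrac12\bigl((Y^\top Y)^{1/2}+\sym Y\bigr)\Bigr),\qquad S(Y):=\frac{S'(Y)}{\tr S'(Y)} .
\]
Then $S$ is continuous, $\tr S(Y)=1$, and all eigenvalues of $S(Y)$ are at least $\delta/3$. We claim that the system
\begin{equation}\label{system}
 \sym(gZg^{-1})=S(g\,\Xi\,g^{-1}),\qquad a(\pi(H(X),x))=o
\end{equation}
has a solution in a compact subset of $\Omega$ that does not depend on $\epsilon$.

\smallskip
\emph{Step 3: existence of a solution.}
Fix a vertex $V$ of $\RR$ and a matrix $S_1$ of trace $1$ which is a strictly positive combination of the six matrices $uu^\top$, $u\in U(V)$. For $0\le s\le1$ put
\[
 Z_s:=(1-s)Z+sQ,\qquad g_s:=(1-s)g+sI,\qquad S_s:=(1-s)S(g\,\Xi\,g^{-1})+sS_1,
\]
and consider on $\Omega$ the continuous map
\[
 \Psi_s(X,x):=\Bigl(\sym(g_sZ_sg_s^{-1})-S_s,\ \ (1-s)\,a(\pi(H(X),x))+s(x-v_0)\Bigr).
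\]
By \eqref{du}, we can write $Z_s=\sum_uc_ud_u^su^\top$ with $u^\top d_u^s=1$ and $|d_u^s|\le C'/|u|$, where $C'$ depends only on $K$.

At a zero of $\Psi_s$, the matrix $Z_s$ is similar to $S_s+W$ with $W$ skew-symmetric. Hence $\sum c_u=\tr Z_s=1$. By Lemma~\ref{cayley}, $\det Z_s\ge\det S_s$, which is bounded below by a positive constant independent of $s$ and $\epsilon$. In the Cauchy--Binet expansion of $\det Z_s$, only the at most $16$ spanning trees of $U(H)$ contribute. So some tree $\{u,u',u''\}\subseteq U(H)$ satisfies
\[
 \frac{c_uc_{u'}c_{u''}}{|u|\,|u'|\,|u''|}\ge C''>0,
\]
with $C''$ independent of $s$ and $\epsilon$. Thus this tree belongs to a fixed finite list, and its three coefficients are bounded away from zero. Consequently $H$ lies in a finite union of bounded faces, and $Q$ lies in a compact set of positive definite matrices. This confines $X=H-Q$ to a compact set on which $Q(X)\succ0$. By \eqref{support} for the same tree, $\supp\pi(H,x)$ lies within a bounded distance of $x$. Now \eqref{outward} shows that $x$ is bounded too.

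So all zeros of all $\Psi_s$ lie in one compact subset of $\Omega$, and $\Psi_0$ and $\Psi_1$ have the same Brouwer degree at the origin \cite[Chapter~1]{De}. We have $\Psi_1(X,x)=(Q(X)-S_1,\,x-v_0)$. Since $V$ is the only minimizer of $\tr(S_1H)$ on $\RR$, the only zero of $\Psi_1$ is $(V-S_1,v_0)$. Near this zero $Q(X)=V-X$. Hence the degree is $\pm1$, and $\Psi_0$ has a zero. This proves the claim.

\smallskip
\emph{Step 4: passing to the limit.}
Take solutions of \eqref{system} for a sequence $\epsilon\to0$ along which they converge in $\Omega$. At the limit point $\pi$ is balanced, $\sum c_u=1$, and the vectors with $c_u>0$ span $\R^3$. Let $U$, $f$ and $\Xi$ belong to this point. The set $f(K)$ lies in the convex hull of a $U$-cell, and $\xi_u\in Df(K)$. Hence $|v^\top\xi_u|\le1$ for all $u,v\in U$. So $\Xi$ does not increase the norm $p\mapsto\max_{v\in U}|v^\top p|$, and its spectral radius is at most $1$.

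Let $Y_\epsilon$ be the value of $g\,\Xi\,g^{-1}$ at the solution for $\epsilon$. There $wM=\Xi Z^{-1}$ and $\tr M\ge1$. Thus \eqref{system} and Lemma~\ref{cayley} give
\begin{equation}\label{wbound}
 w\le\tfrac12\bigl(\tr Y_\epsilon'+\|Y_\epsilon'\|_*\bigr),\qquad
 Y_\epsilon':=S(Y_\epsilon)^{-1/2}\,Y_\epsilon\,S(Y_\epsilon)^{-1/2}.
\end{equation}
Let $\zeta_j$ be the eigenvalues of the limit $\Xi$. Comparing $G_\epsilon$ with an arbitrary fixed $G$ and using \eqref{schur}, we get $\limsup\tr(Y_\epsilon^\top Y_\epsilon)\le\sum|\zeta_j|^2$. So a subsequence of $Y_\epsilon$ converges to a matrix $Y$ with eigenvalues $\zeta_j$, and $Y$ is normal by Schur's inequality. Therefore $Y$ and $S'(Y)$ are diagonal in a common unitary basis. Since $r_j\le1$, the eigenvalues of $S'(Y)$ are $s_j:=\max\{r_j,\delta\}$. In the limit, \eqref{wbound} becomes
\[
 w\le\Bigl(\sum_js_j\Bigr)\sum_j\frac{\operatorname{Re}\zeta_j+|\zeta_j|}{2s_j}
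 =\Bigl(\sum_js_j\Bigr)\sum_j\frac{r_j^2}{s_j}\le\Phi(\Xi).\qedhere
\]
\end{proof}

\section{Proofs of the main results}\label{proofs}

We keep the objects of Proposition~\ref{frame} and put $L:=f(K)$ and $\sigma_k:=\sigma_k(\Xi)$. When the elements of $U$ are numbered, we number $c_u$ and $\xi_u$ accordingly. We have $\xi_u\in DL$ and $w(L,u)\le1$ for all $u\in U$. Hence \eqref{binet} and \eqref{chords} give
\begin{equation}\label{basic}
 \sigma_1\le1,\qquad |\sigma_3|\le 6\vol(L)\,T,
\end{equation}
where $T$ is the sum of $c_uc_{u'}c_{u''}$ over all spanning trees $\{u,u',u''\}\subseteq U$. We verify \eqref{goal} for each type of frame.

\begin{lemma}\label{six}
If $|U|=6$, then \eqref{goal} holds.
\end{lemma}

\begin{proof}
The set $L$ lies in a tetrahedron $P$ of $\TT_U$, so $6\vol L\le1$. By \eqref{alcove} we can number $U$ so that $u_1,\dots,u_4$ are the gradients of the barycentric coordinates of $P$, and
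\[
 u_5=u_1+u_2,\qquad u_6=u_2+u_3 .
\]
For every pair $\{i,j\}\ne\{5,6\}$, the tetrahedron $P$ has width $1$ with respect to one of $u_i\pm u_j$. By Lemma~\ref{octagon}, $m_{ij}\le1$ for these pairs, and $m_{56}\le2$.

Put $z:=\frac12(c_1+c_2+c_3+c_4)$, so that $c_5+c_6=1-2z$. Then
\begin{equation}\label{six2}
 \sigma_2\le\sum_{i<j}c_ic_j+c_5c_6\le\frac32z^2+2z(1-2z)+\frac12(1-2z)^2=\frac{1-z^2}2 .
\end{equation}
Furthermore,
\begin{align*}
 T&=\sum_{i<j<k\le4}c_ic_jc_k+c_5(c_1+c_2)(c_3+c_4)+c_6(c_2+c_3)(c_4+c_1)+2z\,c_5c_6\\
 &\le\frac{z^3}2+(1-2z)z^2+\frac{z(1-2z)^2}2=\frac{z(1-z)^2}2 .
\end{align*}
Now \eqref{goal} follows from \eqref{basic} and \eqref{sharp}.
\end{proof}

\begin{lemma}\label{fourfive}
If $|U|\in\{4,5\}$, then \eqref{goal} holds strictly.
\end{lemma}

\begin{proof}
We verify \eqref{linear}. If $U$ contains a triangle, then $6\vol L\le1$ by Lemma~\ref{prism}, and $m_{ij}\le1$ for any two edges of a triangle by Lemma~\ref{octagon}.

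\emph{Case 1:} $U$ is a triangle with a pendant edge. Let $y$ be the coefficient of the pendant edge. Then
\[
 \sigma_2\le\tfrac13(1-y)^2+2y(1-y)\le\tfrac35,\qquad
 |\sigma_3|\le\tfrac13y(1-y)^2\le\tfrac4{81}.
\]
So the left side of \eqref{linear} is less than $0.96$.

\emph{Case 2:} $U$ is a four-cycle with a chord. Write $U=\{u_1,\dots,u_4,u_1+u_2\}$ with $u_1+\dots+u_4=o$, and let $y<1$ be the coefficient of the chord. The chord forms a triangle with each $u_i$. Apply Lemma~\ref{fourcycle} to the coefficients $c_i/(1-y)$, and denote the resulting quantities by $\sigma_2'$ and $T'$. Then
\[
 \sigma_2\le(1-y)^2\sigma_2'+y(1-y),\qquad T\le(1-y)^3T'+\tfrac14y(1-y)^2 .
\]
Since $T'\le\frac1{16}$, we have $7.2(1-y)T'\le6T'+(0.075-0.45y)_+$. Hence the left side of \eqref{linear} is at most
\[
 h(y):=(1-y)^2\bigl(0.8908+(0.075-0.45y)_++1.8y\bigr)+y(1-y).
\]
Explicitly,
\[
 h(y)=\begin{cases}
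 0.9658+0.4184y-2.7342y^2+1.35y^3&\text{for }y\le\frac16,\\
 0.8908+1.0184y-3.7092y^2+1.8y^3&\text{for }y\ge\frac16.
 \end{cases}
\]
On each of the intervals $[0.1,\frac16]$ and $[\frac16,1]$, the derivative of $h$ is convex and negative at both ends. So $h$ decreases on $[0.1,1]$. For $y\le0.1$ we have
\[
 h(y)\le0.9658+0.4184y-2.5992y^2<0.9827 .
\]

\emph{Case 3:} $U$ is a four-cycle. Write $U=\{u_1,\dots,u_4\}$ with sum $o$. In the coordinates $y_i=u_i^\top p-k_{u_i}$, the cell is $\{y\in\{0,1\}^4:\sum y_i=k\}$ for some $k$. It is an octahedron for $k=2$ and lies in a prism otherwise. Hence $|\sigma_3|\le1.031\,T$ by Lemmas~\ref{prism} and~\ref{octahedron}.

Every subset $E$ of the cell with $1\le|E|\le4$ satisfies
\begin{equation}\label{widthsum}
 w(E,u_1+u_2)+w(E,u_1+u_3)+w(E,u_2+u_3)\le4 .
\end{equation}
Indeed, for $k\ne2$ each term is at most $1$. For $k=2$ the three sums $y_i+y_j$ take values in $\{0,1,2\}$, and at each vertex exactly one of them differs from $1$. So the left side is at most $|E|$. By \eqref{carath}, inequality \eqref{widthsum} also holds with $L$ in place of $E$.

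If one of these three widths of $L$ is at most $1$, then Lemma~\ref{fourcycle} applies after renumbering. Otherwise Lemma~\ref{octagon} gives $m_{ij}\le w(L,u_i+u_j)$. Complementary pairs have the same width, and the three excesses over $1$ have sum at most $1$. Thus $\sigma_2\le\sum_{i<j}c_ic_j+\frac12\sum c_i^2=\frac12$. In both situations $(\sigma_2)_++6T\le0.8908$ and $T\le\frac1{16}$. Therefore the left side of \eqref{linear} is at most
\[
 0.8908+\tfrac1{16}(7.2\cdot1.031-6)<0.98 .\qedhere
\]
\end{proof}

\begin{lemma}\label{three}
If $|U|=3$, then \eqref{goal} holds strictly.
\end{lemma}

\begin{proof}
We use Part~III of Proposition~\ref{frame}, and put $\phi:=1-\theta$. For $1\le i<j\le3$ let
\[
 \alpha_{ij}^\pm:=w(L,e_i\pm e_j)-1,\qquad b_{ij}:=(\alpha_{ij}^+)_+(\alpha_{ij}^-)_+\in[0,1].
\]
Put $b:=b_{12}+b_{13}+b_{23}$ and $\eta:=2-6\vol L$. Then $m_{ij}\le1+b_{ij}$ by Lemma~\ref{octagon}, and $\eta\ge0$ by Lemma~\ref{cube}. We first show that
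\begin{equation}\label{tradeoff}
 b\le1+\tfrac53\eta,\qquad\text{and all }b_{ij}<1\text{ if }\eta=0 .
\end{equation}

\emph{Case (a).} Lemma~\ref{cube}.I gives $\eta\ge\phi^3$. For $E\subseteq\{0,1\}^3$ let $s_{ij}(E)$ be $2$, $1$ or $0$ according as the projection of $E$ to the coordinates $i,j$ has four, three or fewer points. Then
\[
 w(E,e_i+e_j)+w(E,e_i-e_j)-2\le s_{ij}(E).
\]
For a Kuhn simplex all $s_{ij}$ equal $1$. Now let $|E|\le4$, and let $E$ miss both ends of an edge. If $s_{13}(E)=s_{23}(E)=2$, then $E$ consists of a diagonal of the bottom face and a diagonal of the top face. These diagonals are parallel, since otherwise $E$ would meet every edge. So $s_{12}(E)=0$. It follows that $\sum s_{ij}(E)\le4$ for every such $E$.

By \eqref{carath}, there are numbers $s_{ij}\in[0,2]$ with sum at most $4$ such that $\alpha_{ij}^++\alpha_{ij}^-\le\phi s_{ij}+\theta$. Hence $b_{ij}\le\frac14(\phi s_{ij}+\theta)^2$. The sum of these bounds is convex in $(s_{ij})$ and is largest at $(2,2,0)$. Therefore
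\[
 b\le\tfrac14(3+2\phi+3\phi^2)\le1+\tfrac53\phi^3 ,
\]
where the last step uses $20\phi^3-9\phi^2-6\phi+3=(2\phi-1)^2(5\phi+\frac{11}4)+\frac14$. If $\eta=0$, then $\phi=0$ and $b_{ij}\le\frac14$.

\emph{Case (b).} The Kuhn simplex contains at most one of $(0,0,0)$ and $(1,1,1)$. So Lemma~\ref{cube}.II gives $\eta\ge\phi^3-0.031$. Its widths with respect to the three vectors $e_i+e_j$ are $2,1,1$ in some order. Together with \eqref{widthsum} for subsets of the octahedron and \eqref{carath}, this gives $\sum\alpha_{ij}^+\le1$. For each pair $i<j$, the Kuhn simplex has width $1$ with respect to one of $e_i\pm e_j$, so $b_{ij}\le\phi$.

If all $\alpha_{ij}^+\ge0$, then $b\le\sum\alpha_{ij}^+\le1$. Otherwise one $b_{ij}$ vanishes, and
\[
 b\le2\phi\le1+\tfrac53(\phi^3-0.031).
\]
The last inequality holds because the difference of its two sides is smallest at $\phi^2=\frac25$, where it exceeds $0.1$. If $\eta=0$, then $\phi<1$, and so all $b_{ij}<1$. This completes the proof of \eqref{tradeoff}.

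\smallskip
Now number the coordinates so that $c_1\ge c_2\ge c_3>0$. If $c_1\ge\frac35$, then
\[
 \sigma_2\le2c_1(1-c_1)+\tfrac12(1-c_1)^2\le0.56,\qquad |\sigma_3|\le\tfrac12c_1(1-c_1)^2\le0.048,
\]
and \eqref{linear} holds. So let $c_1<\frac35$. By \eqref{tradeoff} and \eqref{basic},
\begin{align}
 \sigma_2&\le c_1c_2+c_3(1-c_3)+b_{12}c_1c_2+(b-b_{12})c_1c_3\notag\\
 &\le2c_1c_2+c_3(1-c_3)+\tfrac53\eta\,c_1c_3,\label{tree2}\\
 2\sqrt{\omega|\sigma_3|}&\le2\sqrt{\omega(2-\eta)c_1c_2c_3}
 \le2\sqrt{2\omega c_1c_2c_3}-\eta\sqrt{\omega/2}\,\sqrt{c_1c_2c_3}.\notag
\end{align}
We have $c_1c_3\le\sqrt{c_1}\sqrt{c_1c_2c_3}$ and $\frac53\sqrt{c_1}<\sqrt{5/3}<\sqrt{\omega/2}$. So the two terms containing $\eta$ have a negative sum if $\eta>0$. With $z:=c_3$ we have $2c_1c_2\le\frac12(1-z)^2$, and by \eqref{sharp} the remaining terms have sum at most $\gamma$. This proves \eqref{goal}.

Equality would require $\eta=0$, $c_3=1/\omega$ and $c_1=c_2$. But then $c_3<c_2$ and $b_{12}<1$, so \eqref{tree2} is strict.
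\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
An unbounded lattice-free $K\in\KK^3$ is contained in a unimodular image of $K'\times\R$ with a lattice-free $K'\in\KK^2$, see \cite{Lo,BCCZ}. By Hurkens' theorem, $w(K)\le1+2/\sqrt3<\omega$ in this case.

Let $K$ be bounded. By \eqref{basic} and Lemmas~\ref{six}--\ref{three}, the matrix $\Xi$ of Proposition~\ref{frame} satisfies the hypotheses of Lemma~\ref{spectral}. Hence
\[
 w(K)\le\Phi(\Xi)\le\omega ,
\]
which is \eqref{mainineq}.

Now suppose that $w(K)=\omega$. We show that this determines $K$ up to unimodular transformations. In view of Theorem~\ref{cs}, this will finish the proof.

By Lemma~\ref{spectral} we have $\sigma_1=1$, $\sigma_3>0$ and equality in \eqref{goal}. Thus $|U|=6$, and all estimates in the proof of Lemma~\ref{six} are tight. In particular $z=1/\omega$, and \eqref{six2} forces $c_1=\dots=c_4>0$ and $c_5=c_6>0$. By \eqref{binet} it follows that
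\begin{equation}\label{tight}
 u_i^\top\xi_i=1,\qquad m_{56}=2,\qquad m_{ij}=1\quad\text{for }\{i,j\}\ne\{5,6\},
\end{equation}
and that $\det(u_i,u_j,u_k)\det(\xi_i,\xi_j,\xi_k)=1$ for every spanning tree. By \eqref{chords} we get $L=P$. So $M$ is invertible, and $\supp\pi$ consists of all four vertices of $P$.

Use the linear coordinates $u_5^\top x$, $u_6^\top x$, $(u_2+u_4)^\top x$, and the dual coordinates for the $u_i$. Then $u_5=e_1$, $u_6=e_2$, each of $u_1,\dots,u_4$ has the form $\frac12(\varepsilon_1,\varepsilon_2,\varepsilon_3)$ with signs $\varepsilon_k$, and
\[
 DP=\{\xi:\|\xi\|_\infty\le1,\ \|\xi\|_1\le2\}.
\]
By \eqref{tight}, $\xi_5=(1,s,0)$ and $\xi_6=(-s,1,0)$ with $s=\pm1$. Exchanging the labels $1,3$ and the labels $5,6$ changes the sign of $s$. So we may assume $s=1$.

Let $i\le4$ and $u_i=\frac12(\varepsilon_1,\varepsilon_2,\varepsilon_3)$. The condition for the tree $\{u_5,u_6,u_i\}$ shows that the third coordinate of $\xi_i$ is $\varepsilon_3$. If $\varepsilon_1=\varepsilon_2$, then $m_{i5}=1$ forces the first coordinate of $\xi_i$ to vanish. Otherwise $m_{i6}=1$ forces the second to vanish. The remaining coordinate is determined by $u_i^\top\xi_i=1$. Altogether,
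\[
 \xi_u=Bu\quad\text{for all }u\in U,\qquad\text{where }
 B:=\begin{pmatrix}1&-1&0\\1&1&0\\0&0&2\end{pmatrix}.
\]

By \eqref{du}, $u^\top M^{-1}Bu=u^\top d_u=\omega$ for all $u\in U$. The matrix $S:=\diag(1,1,2)$ satisfies $u^\top Su=1$ for all $u\in U$, and the six matrices $uu^\top$ span the symmetric matrices. Hence $M^{-1}B=\omega(S+W)$ with $W$ skew-symmetric. The matrix $S^{-1/2}BS^{-1/2}$ has trace $3$ and singular values $\sqrt2,\sqrt2,1$. So \eqref{trace} and Lemma~\ref{cayley} give
\[
 \omega\le\omega\tr M=\tr\bigl(B(S+W)^{-1}\bigr)\le\tfrac12(3+1+2\sqrt2)=\omega .
\]
By the equality statement of that lemma, $W$ is uniquely determined in our coordinates, and hence so is $M$.

Finally, $K=f^{-1}(P)$ is the tetrahedron defined by $\beta_p\ge0$, where $p$ runs through the vertices of $P$ and $\beta_p(v)=\pi_p(1-a_p^\top(v-v_0))$. The numbers $\beta_p(v)$ are the barycentric coordinates of $f(v)$ in $P$. Their linear parts are therefore determined by $M$. Equality in \eqref{trace} gives $\beta_p(p)=0$, which determines their constant terms. Thus the position of $K$ relative to the labeled tetrahedron $P$ is determined. Since the vertices of $P$ form an affine basis of $\Z^3$, the body $K$ is unique up to unimodular transformations.
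\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By \cite{KL}, $\mu_1(K)=1/w(K)$, and $\mu_3(K)$ is the largest $t$ for which $tK$ has a lattice-free translate. Apply Theorem~\ref{main} to a lattice-free translate of $\mu_3(K)K$. This gives the inequality and shows that equality requires $K$ to be homothetic to a unimodular image of $\Delta$. Conversely, $\mu_3(\Delta)\ge1=\omega\mu_1(\Delta)$, and the ratio $\mu_3/\mu_1$ is invariant under homotheties and unimodular transformations.
\end{proof}

\end{document}
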